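\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\vol}{\mathrm{vol}}

\begin{document}

\title[Flat manifolds with two Lorentzian factors]{Closed flat manifolds with two Lorentzian factors are complete}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C50; Secondary 53C22, 57N16}

\begin{abstract}
We prove that a closed flat semi-Riemannian manifold is geodesically complete if its tangent bundle is the orthogonal sum of two parallel Lorentzian subbundles. That is, the Markus conjecture holds for linear holonomy in $\OO(1,m)\times\OO(1,n)$, a group of real rank two and discompacity two. Nothing is assumed about the developing map or the fundamental group. The leaves of each of the two parallel foliations are convex. We show that incomplete leaves with different null directions force complete null hyperplanes in the other factor, and we then exclude every incomplete configuration by means of the parallel volume.
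\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Compactness does not make an indefinite metric geodesically complete, and the question is delicate even when the metric is flat. It is then a case of the Markus conjecture, which predicts that a closed affine manifold with parallel volume is complete. Carri\`ere \cite{Car} settled the Lorentzian case by proving that the universal cover is convex. His argument uses that a divergent sequence in $\OO(1,m)$ collapses a ball in only one direction: the group has \emph{discompacity one}. Here, we deal with $\OO(1,m)\times\OO(1,n)$, which can collapse two directions at once. The universal cover might then branch around subspaces of codimension two.

A manifold $M$ with this holonomy carries two parallel Lorentzian foliations. The proof that it is complete has four parts.
\begin{enumerate}
\item In the universal cover, each leaf is a whole Minkowski space, or a half-space or slab with null boundary (Proposition \ref{p:strip}).
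\item A leaf which meets two non-parallel incomplete leaves of the other foliation contains complete null hyperplanes along which that foliation is incomplete. We call them \emph{barriers} (Corollary \ref{c:barrier}).
\item If the universal cover contains a product of two timelike cones, then $M$ is complete (Proposition \ref{p:cone}).
\item Two barriers control the deck transformations which bring the region between them back to itself. This contradicts either item (3) or the finiteness of the volume (Section \ref{s5}).
\end{enumerate}

\subsection{Leaves and barriers}
Item (1) is Carri\`ere's argument, carried out along a leaf. The main point is item (2). Take a path in one leaf and intersect the convex leaves which cross it. Apart from a negligible set, each boundary point of this intersection determines a null direction in the \emph{other} factor. We show that this direction has zero derivative with respect to the position along the path. By an argument of Sard type, it is constant (Lemma \ref{l:const}).

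\subsection{Cones and volume}
Item (3) is a relative version of the argument of Goldman and Hirsch \cite{GH}. The volume can be computed with any equivariant map, and a region which is stable under a cone can be pushed off itself equivariantly. Item (4) rests on the fact that a pair of non-parallel null covectors has compact stabilizer in the Lorentz group.

\subsection{The completeness theorem}
Our main result is the following.

\begin{theorem}\label{main}
Let $(M,g)$ be a closed flat semi-Riemannian manifold whose tangent bundle is the orthogonal sum of two parallel Lorentzian subbundles. Then $g$ is geodesically complete.

Equivalently, every closed affine manifold with linear holonomy in $\OO(1,m)\times\OO(1,n)$, $m,n\geq1$, is complete.
\end{theorem}

Tomanov \cite{Tom} proved that an affine crystallographic group is virtually polycyclic when all the simple factors of a Levi subgroup of the Zariski closure of its linear part have real rank at most one. So we obtain:

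\begin{corollary}
Such a manifold, if connected, is the quotient of $\R^{1,m}\times\R^{1,n}$ by a virtually polycyclic group.
\end{corollary}

With a single Lorentzian factor, completeness is known for all closed locally symmetric manifolds, by work of Carri\`ere, Klingler, Leistner--Schliebner, Leistner--Munn and Allout--Hanounah \cite{Car,Kli,LS,LM,AH}. The Markus conjecture also holds for nilpotent or distal holonomy \cite{FGH,Fri}, and for solvable holonomy under a bound on the rank \cite{GH}.

The closest results beyond discompacity one concern \emph{Kleinian} manifolds, that is, quotients of open subsets of affine space. Tholozan \cite{Tho} treats $\mathrm{U}(1,n)$ and $\mathrm{SO}(3,\mathbb{C})$. Diaf, Galiay and Hanounah treat $\mathrm{SO}(2,2)$ in \cite{DGH1}, and solvable groups and semisimple groups of rank one in \cite{DGH2}. Theorem \ref{main} does not need the Kleinian hypothesis. As far as we know, it is new already for $m=n=1$, and for general $m,n$ it is new even for Kleinian manifolds.

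\subsection{Examples and prospects}
Section \ref{s6} gives a closed example with discompacity two, and a non-compact one which shows why convexity of the leaves is not enough. Our proof uses the splitting in an essential way. It does not decide the case of arbitrary holonomy in $\OO(2,2)$, recorded as open in \cite{AH}, nor the case of three Lorentzian factors.

\section{The leaves of the two foliations}\label{s2}

\subsection{Framework}
Let $V=V_1\times V_2$ be a product of two Minkowski spaces of dimension at least two and signature $(-,+,\dots,+)$. Passing to a finite cover of a component, we assume that $M$ is connected and that its holonomy preserves the orientation and the time orientation of each $V_i$. Let $X$ be the universal cover, $\Gamma$ the deck group and $D=(D_1,D_2)\colon X\to V$ the developing map. The group $\Gamma$ acts on $V$ through the holonomy, and $dD$ identifies each $T_zX$ with $V$. Completeness means that $D$ is bijective.

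A \emph{lift} of a subset of $V$ is the image of a continuous section of $D$ over it. Two sections over a connected set which agree at a point are equal. Hence:
\begin{equation}\label{glue}
\text{if two lifts of convex sets meet, then $D$ is injective on their union.}
\end{equation}

The \emph{$i$-leaf} $F_i(z)$ is the leaf through $z\in X$ of the foliation tangent to $V_i$. We put $L_i(z)=D_i(F_i(z))$. A \emph{strip} is either $V_i$, or an open half-space or slab of $V_i$ bounded by null hyperplanes. The \emph{direction} of a proper strip is the linear hyperplane parallel to its boundary. Notice that a hyperplane which misses a strip is parallel to it. In particular, disjoint or nested proper strips are parallel.

\subsection{Wick rotation}
Choose $\Gamma$-invariant future unit timelike vector fields $T_i$ tangent to $V_i$. The Riemannian metric
\[
h=g+2\,g(T_1,\cdot)^2+2\,g(T_2,\cdot)^2
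\]
is complete, and distances in $X$ refer to it. Since $M$ is compact, $T_i$ is a Lipschitz map from $X$ to the hyperbolic space of unit future vectors of $V_i$.

Let $B^i_z\subset V_i$ be the open unit ball of $h_z$, and let $B_z=B^1_z\times B^2_z$. After multiplying $g$ by a constant, $\exp_z$ is defined on $B_z$, and the sets $\hat B_z=\exp_z(B_z)$ embed in $M$ and have uniformly bounded diameter. For a covector $\xi$ on $V_i$, put $|\xi|_z=\sup_{B^i_z}\xi$. If $\xi$ is null, then $|\xi|_z=\sqrt2\,|\xi(T_i(z))|$.

Fix also Minkowski coordinates $(t,x)$ on each $V_i$, with their Euclidean norm. On $T_i(z)^\perp\subset V_i$ we have $h_z=g$, so $B^i_z$ contains the Euclidean unit disc of this hyperplane. Put $\Pi_i(z)=D_iz+T_i(z)^\perp\subset V_i$. A sequence in $X$ \emph{escapes} if it leaves every compact set while its image under $D$ converges.

\begin{lemma}\label{l:spread}
Let $(z_k)$ escape, let $\Pi_i(z_k)$ tend to a null hyperplane $N$, and let $a\in N$. Then there is an escaping sequence $y_k\in F_i(z_k)$ with $D_iy_k\to a$. Moreover, for $j=1,2$, if $\Pi_j(z_k)$ has a null limit, then $\Pi_j(y_k)$ has the same limit.
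\end{lemma}

\begin{proof}
Write $T_j=\lambda\cdot(1,\omega)$ with $|\omega|<1$, and put $\theta_z=dt-\omega(z)\cdot dx$. This covector has kernel $T_j(z)^\perp$, and $|\theta_z|_z=1/\lambda(z)$. A limit of $\Pi_j(z_k)$ is null exactly when $\lambda(z_k)\to\infty$. Along a path of bounded length from $z$ to $y$, the point $T_j$ moves a bounded hyperbolic distance. So $h$ changes by a bounded factor, and
\begin{equation}\label{e:theta}
\omega(y)-\omega(z)=O(1/\lambda(z)),\qquad \theta_z(D_jy-D_jz)=O(1/\lambda(z)).
\end{equation}
The vector field tangent to $T_i^\perp\subset V_i$ with constant $x$-component $e$ has $h$-norm at most $|e|$, so it is complete. Take $e=x(a)-x(D_iz_k)$, and let $y_k$ be the image of $z_k$ under its flow at time one. Then $y_k$ is at bounded distance from $z_k$, and \eqref{e:theta} gives both assertions.
\end{proof}

\subsection{Convexity and limits of leaves}
The first assertion below is a leafwise form of Carri\`ere's convexity theorem \cite{Car}. The others describe how the leaves vary.

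\begin{proposition}\label{p:strip}
Each $L_i(z)$ is a strip, and $D_i\colon F_i(z)\to L_i(z)$ is bijective. Moreover, if $z_k\to z$, the following hold.
\begin{enumerate}
\item[(a)] If $a_k\to a\in L_i(z)$, then $a_k\in L_i(z_k)$ for large $k$, and the points of $F_i(z_k)$ over $a_k$ tend to the point of $F_i(z)$ over $a$. In particular, any limit of boundary hyperplanes of $L_i(z_k)$ misses $L_i(z)$.
\item[(b)] If $y_k\in F_i(z_k)$ escapes and $\Pi_i(y_k)$ has a null limit, then this limit misses $L_i(z)$.
\item[(c)] If $y_k\in F_i(z_k)$ and $D_iy_k\to a\in\partial L_i(z)$, then $(y_k)$ escapes and $\Pi_i(y_k)$ tends to the boundary hyperplane of $L_i(z)$ through $a$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Delta\subset V_i$ be the domain of $\exp_z|_{V_i}$, which is open and star-shaped. Suppose that a segment $(v_s)_{0\le s\le1}$ has its ends in $\Delta$ but is not contained in it. The function $f(s)=\inf\{1/r: r>0,\ rv_s\in\Delta\}$ is upper semicontinuous, and $f(0),f(1)<1\le\max f$. Put $\psi(s)=1+\delta s(1-s)$. For small $\delta>0$, the quotient $f/\psi$ attains its maximum $\kappa$ at an interior point $s_0$. Then
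\[
A=\{rv_s: 0\le s\le1,\ 0\le r\kappa\psi(s)<1\}\subset\Delta,\qquad a=\frac{v_{s_0}}{\kappa\psi(s_0)}\notin\Delta .
\]
Near $a$, the complement of $A$ in its plane is strictly convex.

Let $a_k\to a$ radially in $A$, so that $y_k=\exp_z a_k$ escapes. The ball $B^i_{y_k}$ contains a segment of this plane, centred at $0$ and of fixed small length. One half of its translate by $a_k$ lies in $A$. By strict convexity, the ends of these halves accumulate at a point of $A$. So infinitely many $\hat B_{y_k}$ meet a fixed compact set, which is absurd.

Thus $\Delta$ is convex, for every $z$. Consequently, two points of a leaf which are joined to a third by geodesic segments are joined to each other. It follows that $F_i(z)=\exp_z\Delta$, which $D_i$ maps bijectively onto a convex set.

Item (a) holds because the domain of $\exp$ is open, and (b) follows from (a) and Lemma \ref{l:spread}. In (c), suppose that $y$ is an accumulation point of $(y_k)$. Then $L_i(y)$ meets $L_i(z)$, so the two leaves coincide by (a), against $a\notin L_i(z)$. So $(y_k)$ escapes. If $T_i(y_k)$ had a bounded subsequence, the corresponding $\hat B_{y_k}$ would contain the points of $F_i(z_k)$ over a fixed point of $L_i(z)$, and these converge. Hence every limit of $\Pi_i(y_k)$ is a null hyperplane through $a$, and it misses $L_i(z)$ by (b).

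When $z_k=z$, this hyperplane also lies in the closure of $L_i(z)$, by Lemma \ref{l:spread}. So $L_i(z)$ is a strip, and (c) follows.
\end{proof}

\section{Barriers}\label{s3}

In this section we study how the leaves of one foliation vary along a leaf of the other. Everything remains valid with the factors exchanged.

\subsection{The construction}
Let $F$ be a $1$-leaf, identified with its strip, and let $\{q_0\}=D_2(F)$. For $p\in F$, let $L(p)\subset V_2$ be the strip of the $2$-leaf through $p$. For $q\in L(p)$, let $\sigma(p,q)$ be the point of that leaf over $q$. Then $\sigma$ is a continuous section of $D$ over an open set. Let $S(p,q)$ be the $1$-leaf through $\sigma(p,q)$, again identified with its strip. By continuity we have two rules.
\begin{itemize}
\item[(R1)] If $A\subset F$ is path connected and $q\in L(p)$ for all $p\in A$, then $\sigma(A\times\{q\})$ lies in a single $1$-leaf.
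\item[(R2)] If $q\in L(p)$ and $a\in S(p,q')$ for all $q'\in[q_0,q]$, then $q\in L(a)$ and $S(a,q)=S(p,q)$.
\end{itemize}

Let $K\subset F$ be a compact polygonal path. The set
\[
C=C(K)=\bigcap_{p\in K}L(p)
\]
is convex and open. For $q\in C$, the leaf $S(p,q)$ does not depend on $p\in K$, and we denote it by $S(q)$. We may \emph{change the base}, replacing $F$ by any $S(q)$ with $q\in C$. This does not alter the $2$-leaves through $K$.

Given $q\in\partial C$, call $p\in K$ \emph{free} if $q\in L(p)$. Some point of $K$ is not free. Let $\partial'C$ be the open subset of $\partial C$ where some point is free. A point of $\partial C$ is \emph{smooth} if it has only one supporting hyperplane; this tangent hyperplane is then null.

Let $p$ be free for $q\in\partial'C$, and suppose that $a\in S(q')$ for all $q'\in[q_0,q)$, as is the case for $a\in K$. Then
\begin{equation}\label{e:star}
a\in S(p,q)\ \Longrightarrow\ q\in L(a),\qquad\quad a\in\partial S(p,q)\ \Longrightarrow\ q\notin L(a).
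\end{equation}
The first implication is (R2). For the second, suppose that $q\in L(a)$. Both $\sigma(a,q)$ and $\sigma(p,q)$ are limits of points of $S(q')$ as $q'\to q$. By Proposition \ref{p:strip}(a), the strips $S(a,q)$ and $S(p,q)$ are therefore equal or disjoint, and $a\notin\partial S(p,q)$.

Thus, for free $p$, the strip $S(p,q)$ is proper and its boundary meets $K$. Its direction does not depend on $p$, and we denote it by $\ell(q)$. By Proposition \ref{p:strip}(a), $\ell$ is continuous on $\partial'C$.

\begin{lemma}\label{l:conn}
If $C$ is a strip, then $\partial'C$ is a union of boundary hyperplanes. Otherwise $\partial'C$ is connected and dense in $\partial C$.
\end{lemma}

\begin{proof}
The complement of $\partial'C$ in $\partial C$ is $\bigcap_{p\in K}\partial L(p)$. If $C$ is a strip, all the proper $L(p)$ are parallel, and the assertion is clear. Otherwise $\partial C$ is a connected topological hypersurface. If the complement is non-empty, the direction of $L(p)$ is continuous in $p$ by Proposition \ref{p:strip}(a). It is not constant, so it takes three distinct values. Three pairwise non-proportional null covectors are independent. So the complement lies in finitely many affine subspaces of codimension three, and cannot disconnect $\partial C$.
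\end{proof}

\subsection{Constancy of the direction}

\begin{lemma}\label{l:const}
The map $\ell$ is locally constant on $\partial'C$.
\end{lemma}

\begin{proof}
\emph{Step 1: flat points.} Suppose that, near $q\in\partial'C$, the set $C$ coincides with a half-space bounded by a hyperplane $P$. Let $p$ be free, take $a\in K\cap\partial S(p,q)$, and put $N=a+\ell(q)$. By \eqref{e:star}, $P\subset\partial L(a)$. Let $q_k\to q$ in $C$ and $z_k=\sigma(a,q_k)$. By Proposition \ref{p:strip}(c), $\Pi_1(z_k)\to N$ and $\Pi_2(z_k)\to P$.

Let $q'\in P$ be close to $q$. Lemma \ref{l:spread} gives an escaping sequence $y_k=\sigma(a,q_k')$ with $q_k'\to q'$ and $\Pi_1(y_k)\to N$. As $q'_k\in L(a)$, we have $q'_k\in C$, so $y_k$ is in the $1$-leaf of $\sigma(p,q_k')$. By Proposition \ref{p:strip}(b), $N$ misses $S(p,q')$. Hence $\ell(q')=\ell(q)$.

\smallskip
\emph{Step 2: zero derivative.} Let $Z\subset\partial C$ be the set where some vertex of $K$ is not free. It is a finite union of intersections of $\partial C$ with supporting hyperplanes. Fix a vertex $v$. Call $(q,p)\in(\partial C\setminus Z)\times K$ a \emph{smooth pair} if $q$ is smooth and $p\in\partial S(v,q)$. Let $\mathcal G$ be the closure of the set of smooth pairs in $(\partial C\setminus Z)\times K$. It projects onto $\partial C\setminus Z$, and $q\in\partial L(p)$ for all $(q,p)\in\mathcal G$.

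We claim that, given $\varepsilon>0$, each $(q,p)\in\mathcal G$ has a neighbourhood in $\mathcal G$ on which
\begin{equation}\label{e:zero}
\angle\big(\ell(q'),\ell(q'')\big)\le\varepsilon\,|p'-p''|,
\end{equation}
and on which smooth pairs with the same tangent hyperplane have the same $\ell$.

The hyperplane $N=p+\ell(q)$ contains no vertex $v'$. Otherwise $p\in S(v',q)$, and in a nearby smooth pair $(q',p')$ the point $p'$ would be free. So $p$ lies on an edge whose ends $v',v''$ are on opposite sides of $N$. Fix a large $R$, and let $A$ be a compact convex neighbourhood of the disc of radius $R$ about $p$ in $N$, contained in the convex hull of $S(v',q)\cup S(v'',q)$. By Proposition \ref{p:strip}(a), $A\subset S(\tilde q)$ for all $\tilde q$ in the intersection $A'$ of $C$ with a small ball about $q$. Change the base so that $q_0\in A'$. Then $A'\subset L(a)$ for all $a\in A$, by (R2).

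Let $(q',p')$ and $(q'',p'')$ be smooth pairs close to $(q,p)$, with tangent hyperplanes $P',P''$. Put $N'=p'+\ell(q')$ and $N''=p''+\ell(q'')$. By \eqref{e:star} and smoothness, $P'\subset\partial L(a)$ for all $a\in N'\cap A$, and likewise for $P''$ and $N''$.

If $N'$ and $N''$ meet in $A$, then $P'$ and $P''$ bound one strip containing $A'$. They pass through nearby points, so $P'=P''$. If $P'=P''$, then \eqref{e:star} shows that $N'\cap A$ misses $S(v,q'')$ and that $N''\cap A$ misses $S(v,q')$. Both strips lie on the side of $v$, so $N'=N''$. Thus $N'$ and $N''$ are either equal or disjoint in $A$, and their angle is $O(|p'-p''|/R)$. The claim follows by continuity.

\smallskip
\emph{Step 3: conclusion.} Near a point of $\partial'C$, write $\partial C$ as the graph of a convex function over a ball. Let $\beta$ be the graph over a segment. For almost every segment, the smooth points are dense in $\beta$, and $\beta\cap Z$ consists of flat points and finitely many others. It suffices to prove that $\ell$ is constant on such a curve. As $\ell$ is continuous, it is enough to show that $\ell(\beta)$ has zero length, that is, zero one-dimensional Hausdorff measure.

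By Step 1, $\ell(\beta\cap Z)$ is countable. The convex curve $\beta$ has countably many maximal straight segments. The interior points of each are smooth, with a common tangent hyperplane. By Step 2, $\ell$ takes countably many values on these segments too.

Let $\mathcal G_0$ be the part of $\mathcal G$ over the rest of $\beta$. The projection $\mathcal G_0\to K$ is at most two-to-one, because $\partial L(p)$ consists of at most two hyperplanes, neither of which meets $C$. Partition $\mathcal G_0$ into countably many Borel sets on which \eqref{e:zero} holds, and sum over them. The remaining values of $\ell$ form a set of length at most $2\varepsilon\,\mathrm{length}(K)$, and $\varepsilon$ is arbitrary.
\end{proof}

\subsection{Complete null hyperplanes}
If $C$ is not a strip, the last two lemmas show that $\ell$ is constant on $\partial'C$. Moreover, $C$ is the intersection of its tangent half-spaces at the smooth points of $\partial'C$, so two of these are not parallel.

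\begin{proposition}\label{p:inv}
If $C$ is not a strip, then $S(q)+\ell=S(q)$ for every $q\in C$.
\end{proposition}

\begin{proof}
Suppose not. Changing the base, we may assume that $F$ has a boundary hyperplane $N_0$ which is not parallel to $\ell$. Take smooth points $q_1,q_2\in\partial'C$ with non-parallel tangent hyperplanes $P_1,P_2$. For $j=1,2$, take $p_j\in K$ on the boundary of a strip $S(p,q_j)$ with $p$ free, and put $N_j=p_j+\ell$. Then $P_j\subset\partial L(p_j)$. For $0<t<1$, put
\[
q_j^t=q_0+t(q_j-q_0),\qquad K_t=[q_1^t,q_0]\cup[q_0,q_2^t],\qquad C_t=\bigcap_{q\in K_t}S(q).
\]
This is the previous construction with the factors exchanged. It gives a locally constant direction $\ell_t$ on $\partial'C_t$.

For $t$ close to $1$, we will find $p_j^t\in\partial'C_t$ such that $\ell_t(p_j^t)$ tends to the direction of $P_j$. If $C_t$ is a strip, both points will lie on its boundary hyperplane on the side of $N_0$. Lemma \ref{l:conn} then gives $\ell_t(p_1^t)=\ell_t(p_2^t)$, a contradiction.

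By Proposition \ref{p:strip}(a), when $q\in C$ tends to $q_1$ or $q_2$, the boundary hyperplanes of $S(q)$ which meet a given bounded set become parallel to $\ell$. Fix $j$. The distance from $p_j$ to $\partial C_t$ is non-increasing in $t$, and there are two cases.

\emph{The distance tends to zero.} Let $p_j^t$ be a nearest point of $\partial C_t$. It lies on some $\partial S(q)$ with $q$ close to $q_1$ or $q_2$. This strip is not parallel to $N_0$, so $C_t$ is not a strip. Since $p_j^t\in F$, the point $q_0$ is free for $p^t_j$. So $\ell_t(p^t_j)$ is the direction of $L(p_j^t)$, whose boundary meets $K_t$. By Proposition \ref{p:strip}(a), it tends to the direction of $L(p_j)$.

\emph{The distance is bounded below.} Take a segment in $N_j$ from $p_j$ to $N_0$. For $q\in K_t$ close to $q_1$ or $q_2$, the boundary of $S(q)$ stays away from $p_j$, and it is almost parallel to $N_j$ if it comes near the segment. So these strips contain a fixed neighbourhood of the segment. Hence, for $t$ close to $1$, the part of $C_t$ in this neighbourhood does not depend on $t$. Let $p_j^t=p^*$ be the first point of the segment on $\partial C_t$. The point $q_j^t$ is free for it.

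Let $a\in[p_j,p^*)$, let $t_k\to1$ and put $z_k=\sigma(p_j,q_j^{t_k})$. By Proposition \ref{p:strip}(c), $\Pi_1(z_k)\to N_j$ and $\Pi_2(z_k)\to P_j$. Lemma \ref{l:spread} gives an escaping sequence $y_k\in F_1(z_k)$, over points $a_k\to a$, with $\Pi_2(y_k)\to P_j$. Since $a_k\in C_{t_k}$, we have $y_k=\sigma(a_k,q_j^{t_k})$. By Proposition \ref{p:strip}(b), $P_j$ misses $L(a)$. Letting $a\to p^*$, we see that $P_j$ misses the strip of the $2$-leaf through the point of $S(q_j^t)$ over $p^*$. So $\ell_t(p^*)$ is the direction of $P_j$.
\end{proof}

\begin{definition}
The leaf $F$ is \emph{mixed} if two of the strips $L(p)$, $p\in F$, are proper and not parallel. A \emph{barrier} of $F$ is a pair $(N,H)$, where $N\subset F$ is a null hyperplane and $H\subset V_2$ is an open half-space, such that $L(p)\subset H$ and $\partial H\subset\partial L(p)$ for all $p\in N$.
\end{definition}

\begin{corollary}\label{c:barrier}
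Let $F$ be mixed, and let $K\subset F$ be a polygonal path through two points whose strips are proper and not parallel. Then:
\begin{enumerate}
\item[(a)] The section $\sigma$ is defined on $(K+\ell)\times C$.
\item[(b)] Let $q\in\partial'C$ be smooth, with tangent half-space $H\supset C$, and let $p$ be free. If $N\subset\partial S(p,q)$ is a hyperplane meeting $K$, then $(N,H)$ is a barrier.
\item[(c)] In every barrier $(N,H)$ of $F$, the hyperplane $N$ is parallel to $\ell$. In particular, $\ell$ depends only on $F$.
\end{enumerate}
\end{corollary}

\begin{proof}
Item (a) follows from Proposition \ref{p:inv} and (R2). Item (b) follows from (a) and \eqref{e:star}. Thus there are two barriers with hyperplanes parallel to $\ell$ and non-parallel half-spaces. Barriers with non-parallel half-spaces have disjoint hyperplanes, which gives (c).
\end{proof}

\section{Completeness from cones}\label{s4}

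\subsection{A general criterion}
Let $Q=Q_1\times Q_2$, where $Q_i$ is the open future or past timelike cone of $V_i$. It is invariant under the linear holonomy.

\begin{proposition}\label{p:cone}
Suppose that for every $R>0$ there is $z\in X$ such that $\exp_z$ is defined on $Q\cap RB_z$. Then $M$ is complete.
\end{proposition}

\begin{proof}
Let $z_k$ correspond to $R=k$. Using $\Gamma$ and a subsequence, we may assume that $z_k\to z$. Take $y\in\exp_z(Q\cap B_z)$. For large $k$, the lift $\exp_{z_k}(Q\cap kB_{z_k})$ contains $y$, and its convex image contains any given bounded part of $Dy+Q$. So $\exp_y$ is defined on $Q$.

Call any lift of a translate of $Q$ a \emph{cone}. Two translates of $Q$ always contain a third one. By \eqref{glue}, meeting is therefore an equivalence relation on cones. Let $\Omega$ be the union of one class, and let $\Gamma_\Omega$ be its stabilizer. Then $D$ is injective on $\Omega$, and $D\Omega+Q\subset D\Omega$. For $z\in\Omega$, the set $\Omega\cap\hat B_z$ contains $\exp_z(Q\cap B_z)$, whose volume does not depend on $z$. So the translates of $\Omega$, which are equal or disjoint, form a locally finite family. Hence $\Gamma_\Omega$ is cocompact on $\overline\Omega$.

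If $D\Omega=V$, then $\Omega=X$ and we are done. Assume that there is $v\notin D\Omega$. Choose the signs so that $T=\pm T_1\pm T_2$ takes values in $Q$, and consider the equivariant homotopy
\[
s\colon\overline\Omega\times[0,t_0]\to V,\qquad s(z,t)=Dz-t\,T(z).
\]
If $z\in\partial\Omega$, then $Dz\notin D\Omega$ by injectivity, and so $s(z,t)\notin D\Omega$ for all $t$. If $t_0$ is large, $s(\cdot,t_0)$ maps a compact fundamental set into $v-Q$. By equivariance, $s(\overline\Omega,t_0)$ then misses $D\Omega$.

Take $\varphi\in C_c^\infty(X)$, $\varphi\ge0$, with $\sum_{\gamma\in\Gamma_\Omega}\varphi\circ\gamma=1$ near $\overline\Omega$. For $f\in C_c^\infty(D\Omega)$, the form $\omega_f=s^*(f\,\vol)$ is closed, and $\varphi\,\omega_f$ has compact support in $\Omega\times[0,t_0)$. By Stokes' theorem,
\[
\int_\Omega\varphi\,(f\circ D)\,\vol=\pm\int_{\Omega\times[0,t_0]}d\varphi\wedge\omega_f .
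\]
By dominated convergence, this also holds when $f$ is the characteristic function of $D\Omega$. The left side is then positive. But $\omega_f$ is now $\Gamma_\Omega$-invariant, so the integral on the right is
\[
\sum_\gamma\int(\varphi\circ\gamma)\,d\varphi\wedge\omega_f=\int\varphi\;d\Big(\sum_\gamma\varphi\circ\gamma^{-1}\Big)\wedge\omega_f=0,
\]
a contradiction.
\end{proof}

\subsection{Absence of corners}

\begin{lemma}\label{l:corner}
Let $u$ and $v$ be affine functions on $V_1$ and $V_2$ with non-zero null differentials, such that $\{0\le u\le1\}\subset F$ and $v(q_0)=1$. The following two conditions cannot both hold:
\begin{itemize}
\item if $0<u(p)\le1$, then $L(p)$ contains $\{0\le v\le1\}$;
\item if $u(p)=0$, then $L(p)$ contains $\{0<v\le1\}$ and misses $\{v=0\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that they do. Then $\sigma$ is defined on the convex set where $(u,v)\in[0,1]^2\setminus\{(0,0)\}$. At each point $z$ of this lift,
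\[
|du|_z\le u(z)\qquad\text{or}\qquad|dv|_z\le v(z).
\]
Indeed, otherwise $D\hat B_z$ contains a point $(p,q)$ with $u=v=0$. By \eqref{glue}, $\hat B_z$ contains $\sigma(p,q')$ for some $q'$ near $q$, and so $q\in L(p)$, which is false.

Follow a segment from $(u,v)=(\varepsilon,0)$ to $(0,\varepsilon)$. The first inequality holds at its start, and the second at its end. Both are closed conditions, so both hold at some point $z$. Let $Q$ be the cone on which $du$ and $dv$ are positive. Then $\exp_z$ is defined on $Q\cap RB_z$ for $R=1/\varepsilon-1$. By Proposition \ref{p:cone}, $M$ is complete. This is absurd, as some $L(p)$ is proper.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s5}

We first prove completeness when there are no mixed leaves. Then we show that mixed leaves do not exist.

\subsection{The case without mixed leaves}

\begin{proposition}\label{p:unmixed}
If neither foliation has a mixed leaf, then $M$ is complete.
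\end{proposition}

\begin{proof}
Suppose that $L(p)$ is not constant along some $1$-leaf $F$, say $q\in L(p')\setminus L(p'')$. The points of $[p',p'']\times[q_0,q]$ where $\sigma$ is not defined form a non-empty compact set. Let $(a,b)$ be a minimal one for the product order. Then $\sigma$ is defined on $[p',a]\times[q_0,b]$, except at $(a,b)$.

By (R1) and (R2), $a$ lies on a boundary hyperplane $N$ of $S(p',b)$, whereas $a\in S(p',q')$ for $q'\in[q_0,b)$. The $2$-leaf through $p'$ is not mixed, so the latter strips contain the closed slab between $p'$ and $N$. By the same rules, $L(p)\supset[q_0,b)$ for all $p$ in this slab, and $b\in L(p)$ exactly when $p\notin N$. Since $F$ is not mixed, all the proper $L(p)$ are parallel. This contradicts Lemma \ref{l:corner}.

Thus $L_2(z)$ is constant along both foliations, hence on $X$, and the same holds for $L_1(z)$. It follows that $D$ identifies $X$ with $L_1\times L_2$. Neither factor is a slab: if $L_i=\{|u|<1\}$, then $|u|$ would be a continuous function on $M$ with no maximum. So $X$ contains a translate of some $Q$, and Proposition \ref{p:cone} applies.
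\end{proof}

\subsection{A dichotomy for mixed leaves}
From now on, suppose that $F$ is a mixed leaf, say a $1$-leaf. Let $u$ be an affine function on $V_1$ with $\ker du=\ell$, and put $N_c=\{u=c\}$. We write a barrier as $(c,H)$, and call $c$ its \emph{level}.

Fix $K$ as in Corollary \ref{c:barrier}, and put $C=C(K)$ and $J=u(K)$. Fix smooth points $q_1,q_2\in\partial'C$ whose tangent half-spaces $H_j=\{a_j>0\}$ are not parallel, the $a_j$ being affine functions. They give barriers $(c_j,H_j)$ with distinct levels $c_j\in J$. Here $N_{c_j}$ bounds a strip $S_j=S(p,q_j)$, where $p$ is free for $q_j$.

\begin{lemma}\label{l:many}
There are barriers $(c'_k,H'_k)$ with $c'_k\to c_1$, such that the hyperplanes $\partial H'_k$ are pairwise distinct and not parallel to $\partial H_1$.
\end{lemma}

\begin{proof}
If $p\in S_1$ and $u(p)$ is close to $c_1$, then $p\in K+\ell$, and $L(p)\supset[q_0,q_1]$ by \eqref{e:star}. If all these strips were parallel to $\partial H_1$ or equal to $V_2$, Lemma \ref{l:corner} would be violated. So there are $p_k\in F$, with $u(p_k)\to c_1$, such that $L(p_k)$ is proper and has another direction.

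Apply Corollary \ref{c:barrier} to a segment from $p_k$ to $N_{c_1}$. We get a barrier $(c_k',H_k')$ with $c'_k\to c_1$ and $\partial H_k'$ not parallel to $\partial H_1$. By Proposition \ref{p:strip}(a), no hyperplane occurs infinitely often among the $\partial H'_k$.
\end{proof}

For an interval $I$, let $\mathcal A(I)$ be the space of affine functions on $V_2$ spanned by the constants and by the equations of $\partial H$, for all barriers $(c,H)$ with $c\in I$. By finite dimensionality, it is the same space $\mathcal A$ for all sufficiently small neighbourhoods $I$ of $J$. Let $Y\subset V_2$ be the common kernel of the differentials of its elements. It is spacelike, since $a_1,a_2\in\mathcal A$. So $W=V_2/Y\cong Y^\perp$ is a Minkowski space.

Choose a polygonal path $K^+\supset K$ in $F$ such that the interior $I$ of $u(K^+)$ contains $J$, and $\mathcal A(u(K^+))=\mathcal A$. By Corollary \ref{c:barrier}, the sets $C$ and $C^+=C(K^+)$ are $Y$-invariant, and we have the lift
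\[
U^+=\sigma\big(u^{-1}(I)\times C^+\big).
\]
Let $\mathcal H$ be the set of pairs $(c,H)$, with $c\in I$ and $H$ an open half-space, such that $L(p)\subset H$ for all $p\in N_c$. It contains the barriers with level in $I$. By Proposition \ref{p:strip}(a), it is closed under limits with level in $I$. All its half-spaces contain $C^+$, so they are $Y$-invariant.

Suppose that $\gamma\in\Gamma$ and $\gamma U^+\cap U^+\ne\emptyset$. Then $\gamma$ maps some leaf $S(q)$ to some leaf $S(q')$, with $q,q'\in C^+$. Both leaves are mixed and have the same barriers as $F$ at the levels in $I$. By Corollary \ref{c:barrier}(c), $u\circ\gamma=\alpha_\gamma\circ u$ for an affine map $\alpha_\gamma$ of $\R$. It is increasing, as $\gamma$ preserves the time orientation. Moreover,
\begin{equation}\label{e:act}
(c,H)\in\mathcal H,\quad\alpha_\gamma(c)\in I\quad\Longrightarrow\quad(\alpha_\gamma(c),\gamma H)\in\mathcal H,
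\end{equation}
and barriers go to barriers. If the linear part of $\gamma$ also preserves $Y$, then $\gamma$ induces an element $\bar\gamma$ of $G=\mathrm{Aff}(\R)\times\mathrm{Isom}(W)$.

Let $\Gamma_0$ be the group of all $\gamma$ with $\gamma U^+=U^+$ and $\bar\gamma=1$. Fix a ball $O$ whose closure lies in $C^+$.

\begin{lemma}\label{l:dich}
One of the following holds.
\begin{enumerate}
\item[(i)] There are $\eta_k\in\Gamma$ with $\eta_kU^+\cap U^+\ne\emptyset$, such that $\bar\eta_k$ is defined, $\bar\eta_k\neq1$ and $\bar\eta_k\to1$.
\item[(ii)] The quotient of $\sigma(u^{-1}(J)\times(O+Y))$ by $\Gamma_0$ has finite volume.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix an open interval $J'\supset J$ with closure in $I$. Let $I_0\subset J'$ be a short open interval, and put
\[
U=\sigma\big(u^{-1}(I_0)\times(O+Y)\big),\qquad\mathcal R=\{\gamma\in\Gamma:\gamma U\cap U\ne\emptyset\}.
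\]
We claim that $\bar\gamma$ is defined for $\gamma\in\mathcal R$ and stays in a compact subset of $G$. Since $\mathcal R=\mathcal R^{-1}$, we may assume that $\alpha_\gamma$ has slope at most $1$. As $\alpha_\gamma(I_0)$ meets the short interval $I_0$, the set $\alpha_\gamma(J')$ then lies in a fixed compact subset of $I$. So $\gamma$ maps $\mathcal A(J')=\mathcal A$ into $\mathcal A$, and $\bar\gamma$ is defined.

By \eqref{e:act}, the function $a_j\circ\gamma^{-1}$ is positive on $C^+$. At some point of $O$ it takes a value in $a_j(O)$. So these affine functions form a bounded family. The scalar product of their two null differentials is a fixed non-zero number. The Lorentz group acts properly on such pairs of covectors, so the linear part of $\gamma$ on $V_2$ is bounded. Its translation part on $W$ is bounded too, since $\gamma(O+Y)$ meets $O+Y$. Finally, the slope of $\alpha_\gamma$ is bounded below. Otherwise $\mathcal H$ would contain two non-parallel half-spaces at the same level, and no strip lies in both. This proves the claim.

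Let $\gamma,\gamma'\in\mathcal R$ have sufficiently close images in $G$. Then $D(\gamma U)\subset D(\gamma'U^+)$. Since $\gamma'U^+$ meets $U$, it contains $\gamma U\cap U$, by \eqref{glue}. So $\eta=\gamma'^{-1}\gamma$ satisfies $\eta U^+\cap U^+\neq\emptyset$. If $\bar\eta=1$, then $\eta\in\Gamma_0$, again by \eqref{glue}.

Hence (i) holds if the image of $\mathcal R$ in $G$ is infinite. If it is finite, then $\mathcal R$ lies in finitely many cosets of $\Gamma_0$. The map $\Gamma_0\backslash U\to M$ then has fibres of bounded cardinality, so $\Gamma_0\backslash U$ has finite volume. Covering $J$ by finitely many intervals $I_0$, we obtain (i) or (ii).
\end{proof}

\subsection{The non-discrete case}

\begin{lemma}\label{l:noni}
Alternative \textup{(i)} is impossible.
\end{lemma}

\begin{proof}
After taking a subsequence, suitable powers of $\bar\eta_k$ converge to a non-trivial one-parameter subgroup $(\alpha_t,\gamma_t)$ of $G$. Apply \eqref{e:act} repeatedly to $\eta_k^{\pm1}$, and pass to the limit. We find that this flow preserves $\mathcal H$ as long as the level stays in $I$.

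Suppose that $\alpha_t$ is trivial. For a barrier $(c,H)$ with $c\in I$, we have $\gamma_tH\supset H$ for all small $t$ of either sign, so $\gamma_tH=H$. Thus $\gamma_t$ multiplies an equation of $\partial H$ by a factor $e^{\mu(H)t}$. If $\partial H$ and $\partial H'$ are not parallel, then $\mu(H)+\mu(H')=0$, since scalar products are preserved. If they are parallel and distinct, then $\mu(H)=\mu(H')=0$. Applied to $H_1$ and two of the $H'_k$ of Lemma \ref{l:many}, these relations give $\mu=0$ for all three, and then for every $H$. So $\gamma_t$ is trivial on $\mathcal A$, hence on $W$, a contradiction.

Therefore $\alpha_t$ has at most one fixed point, and we may assume that it moves $c_1$. Put $b_t=a_1\circ\gamma_{-t}$. For small $t$,
\begin{equation}\label{e:curve}
u(p)=\alpha_t(c_1)\quad\Longrightarrow\quad L(p)\subset\{b_t>0\}.
\end{equation}
Take $p_k\in S_1$ with $u(p_k)\to c_1$, and put $z_k=\sigma(p_k,q_1)$ and $w_k=|du|_{z_k}$. Since $p_k+B^1_{z_k}\subset S_1$, we have $w_k\le|u(p_k)-c_1|\to0$.

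For $p\in p_k+B^1_{z_k}$, the strip $L(p)$ contains $q_1+B^2_{z_k}$. So \eqref{e:curve} gives
\[
|db_t|_{z_k}\le b_t(q_1)=o(1)
\]
on an interval of values of $t$ whose length is comparable to $w_k$. For $e\in V_2$, all the functions $t\mapsto db_t(e)$ solve one linear differential equation with constant coefficients. Enlarging a short interval by a fixed factor therefore multiplies their suprema by a bounded factor, because the rescaled solution spaces converge to a space of polynomials. Thus, for any fixed $R$, we have $|db_t|_{z_k}\to0$ uniformly for $|\alpha_t(c_1)-u(p_k)|\le Rw_k$.

Let $Q_1$ point from $N_{c_1}$ into $S_1$, and let $Q_2$ point into $H_1$. Let $k$ be large and $p\in p_k+(\overline{Q_1}\cap RB^1_{z_k})$. The strip $L(p)$ contains $q_0$ and $q_1$. By \eqref{e:curve}, it contains the slab $\{b_t(q_1)\le b_t\le b_t(q_0)\}$, whose width is bounded below. So it contains $q_1+(\overline{Q_2}\cap RB^2_{z_k})$. Hence $\exp_{z_k}$ is defined on $Q\cap RB_{z_k}$. By Proposition \ref{p:cone}, $M$ is complete, which is absurd.
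\end{proof}

\subsection{The discrete case}

\begin{lemma}\label{l:nonii}
Alternative \textup{(ii)} is impossible.
\end{lemma}

\begin{proof}
Write $V_2=W\times Y$. The group $\Gamma_0$ acts trivially on $W$. It acts freely and properly on $u^{-1}(J)\times Y$, preserving each affine space $\Phi_c=N_c\times Y$ and its Lebesgue measure. Let $m(c)$ be the volume of $\Gamma_0\backslash\Phi_c$. Alternative (ii) says that
\begin{equation}\label{e:finite}
\int_Jm(c)\,dc<\infty .
\end{equation}

\emph{Step 1: the action on $u^{-1}(J)\times Y$ is cocompact.} The isometries of $V_1\times Y$ which preserve the factors and $u$ form a compact extension of a unipotent group. Its discrete subgroup $\Gamma_0$ is therefore virtually nilpotent \cite{Aus}. By the Jordan decomposition in its Zariski closure, a subgroup of finite index is a uniform lattice in $\mathsf N\times\mathsf T$, where $\mathsf N$ is connected and unipotent and $\mathsf T$ is a compact torus. So $\mathsf N$ acts properly, hence freely, and $m(c)$ is proportional to the volume of $\mathsf N\backslash\Phi_c$.

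For a unipotent action, there is an affine subspace which meets each orbit of an invariant non-empty Zariski open set exactly once \cite[\S3.1]{CG}. On this subspace, the density of the quotient measure is the absolute value of a determinant of affine vector fields, that is, of a non-zero polynomial. So $m(c)=\infty$ for all $c$, unless $\dim\mathsf N=\dim\Phi_c$. By \eqref{e:finite} the dimensions agree. Thus $\mathsf N$ is transitive on each $\Phi_c$, which proves the step.

\smallskip
\emph{Step 2: a lower bound for $m$.} By \eqref{glue}, $\Gamma_0$ preserves the lift $\sigma(u^{-1}(J)\times C)$. Let $z$ be a point of it at level $c$. Let $T_Y$ be the $Y$-component of $T_2(z)$, and put
\[
w=|du|_z,\qquad\rho=(1+2g(T_Y,T_Y))^{1/2}.
\]
The volumes of $B^1_z\cap\ell$ and $B^2_z\cap Y$ are constant multiples of $1/w$ and $1/\rho$. Since $\hat B_z$ embeds in $M$,
\begin{equation}\label{e:m}
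\frac1{w\rho}\le\kappa\,m(c).
\end{equation}
Here and below, $\kappa$ denotes constants which do not depend on $z$.

\smallskip
\emph{Step 3: crossing from one barrier to the other.} Put $\xi_j=da_j$ and
\[
\tau(z)=\log\big(|\xi_1|_z/|\xi_2|_z\big).
\]
This is a function of $T=T_2(z)$, namely a difference of two Busemann functions. Let $T^\perp$ be the component of $T$ in $\ker\xi_1\cap\ker\xi_2\supset Y$. A direct computation in hyperbolic space gives
\begin{equation}\label{e:bus}
|\xi_1|_z\,|\xi_2|_z=|g(\xi_1,\xi_2)|\,\big(1+g(T^\perp,T^\perp)\big),\qquad|\nabla\tau|^2=\frac4{1+g(T^\perp,T^\perp)}\le\frac8{\rho^2}.
\end{equation}

Fix $q\in C$. On $\sigma(u^{-1}(J)\times(q+Y))$, consider the vector field $\mathrm{grad}_hu/w^2$. It is tangent to the $1$-leaves and $\Gamma_0$-invariant. It has $h$-norm $1/w$, and it increases $u$ at unit rate. By Step 1, it has a trajectory joining a point $z_1$ at level $c_1$ and a point $z_2$ at level $c_2$. Since $T_2$ is Lipschitz, \eqref{e:m} and \eqref{e:bus} give
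\[
|\tau(z_2)-\tau(z_1)|\le\kappa\int_Jm(c)\,dc,
\]
which is finite and independent of $q$.

On the other hand, $q+B^2_{z_j}\subset H_j$, so $|\xi_j|_{z_j}\le a_j(q)$. The first identity in \eqref{e:bus} then yields
\[
\tau(z_2)-\tau(z_1)\ge-2\log\big(a_1(q)\,a_2(q)\big)-\kappa .
\]
The right side tends to $+\infty$ as $q\to q_1$, a contradiction.
\end{proof}

Lemmas \ref{l:dich}, \ref{l:noni} and \ref{l:nonii} show that there are no mixed leaves. Together with Proposition \ref{p:unmixed}, this proves Theorem \ref{main}.\qed

\section{Examples}\label{s6}

\begin{example}[A closed manifold with discompacity two]
Let $A\in\mathrm{SL}(4,\mathbb Z)$ be the companion matrix of the irreducible polynomial $x^4-7x^3+13x^2-7x+1$. Its eigenvalues are $\lambda^{\pm1}$ and $\mu^{\pm1}$, with $\lambda>\mu>1$. Let $x_1,y_1$ and $x_2,y_2$ be the corresponding eigencoordinates. The metric
\[
(2\,dx_1dy_1+dt^2)+2\,dx_2dy_2
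\]
descends to the mapping torus of $A$ on $\R^4/\mathbb Z^4$. Its linear holonomy lies in $\OO(1,2)\times\OO(1,1)$ and contracts two directions. Both foliations have non-compact leaves.
\end{example}

\begin{example}[Convex leaves are not enough]
Remove the plane $\{x_1=x_2=0\}$ from $\R^4$, endowed with $g=2\,dx_1dy_1+2\,dx_2dy_2$. With $r^2=x_1^2+x_2^2$, the metric
\[
h=r^{-2}(dx_1^2+dx_2^2)+r^2(dy_1^2+dy_2^2)
\]
is a Wick rotation of $g$ in each factor. It is invariant under a transitive group of affine maps. So it is complete and has bounded covariant derivative, which is all that the convexity of the leaves requires. Indeed, every leaf is a plane or a half-plane, and none is mixed. Nevertheless $g$ is incomplete, and the developing map of the universal cover is not injective. This is the configuration of Lemma \ref{l:corner}. On a closed manifold, it is the volume argument of Proposition \ref{p:cone} which rules it out.
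\end{example}

\end{document}
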